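\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Char}{Char}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}

\title[Reduction Modulo a Prime and Symmetries of Distributions]{Reduction Modulo a Prime and the Symmetries of Distributions of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{58A30, 58A17, 17B66, 35N10, 53C17, 14J45}
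\keywords{distributions, infinitesimal symmetries, abnormal extremals, symplectification, positive characteristic, rational curves}

\begin{abstract}
In 2020, Doubrov and Zelenko found rank 3 distributions whose symmetry algebras grow with the dimension $n$ of the manifold like the Fibonacci numbers. In this paper, we bound the symmetry algebra of a distribution of any rank which is controllable by abnormal extremals. The bound comes from a sharp counting theorem, proved by reduction modulo a prime. If $q$ is a prime power, then the functions on an $N$-dimensional manifold which satisfy given linear ordinary differential equations of order at most $q$ along bracket-generating vector fields form a space of dimension at most $q^N$. The method has three consequences. First, the symmetry algebra has dimension at most $n2^n$ in odd rank and $n^23^n$ in even rank. Second, when the abnormal extremals have corank $o(n)$, we find the exact growth constant in each rank greater than 2: it is the golden ratio in odd rank and $1+2\cos(2\pi/7)$ in even rank. Third, an $N$-dimensional projective variety whose lines generate its tangent bundle under brackets has degree at most $N!$ and spans a projective space of dimension at most $2^N-1$. Complete flag varieties attain both values.
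\end{abstract}
\maketitle

\section{Introduction}

We prove a sharp bound on the number of solutions of a class of overdetermined linear systems, and we use it to measure how symmetric a distribution can be. The functions on $\RR^N$ which are polynomials of degree less than $q$ in each coordinate form a space of dimension $q^N$. This number turns out to be the maximum even when the coordinate fields are replaced by noncommuting fields, so that most directions are reached only through brackets.

\begin{theorem}\label{Thm: counting}
Let $q$ be a prime power, and let $X_1,\ldots,X_k$ be bracket-generating vector fields on a connected $N$-dimensional manifold, in the smooth or the holomorphic category. Let
\[
P_i=X_i^{m_i}+\sum_{j<m_i}a_{ij}X_i^j,\qquad m_i\le q,
\]
where the $a_{ij}$ are functions. Then the solutions of $P_1f=\cdots=P_kf=0$ form a space of dimension at most $q^N$. Equality holds when the $X_i$ are the simple root vectors on a maximal unipotent subgroup of a complex semisimple group and $P_i=X_i^q$.
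\end{theorem}

For the equations $X_i^qf=0$ on a Lie group, finite-dimensionality is due to Antonelli and Le Donne \cite{ALD}. The closest quantitative tool is the method of Nadel, Campana, and Koll\'ar--Miyaoka--Mori \cite{Nadel,Campana,KMM}, which estimates orders of vanishing along chains of curves. It leads to bounds of the size $\binom{qN}{N}$, exponentially larger than $q^N$.

Our motivation is the search for maximally symmetric distributions. A rank 2 distribution with $5$-dimensional cube on a manifold of dimension $n>5$ has at most $2n-1$ independent symmetries \cite{DayZ}. In rank 3 the growth is much faster: Doubrov and Zelenko \cite{DZlarge} constructed distributions of maximal class with $\mathrm{Fib}_{n-1}+n+2$ symmetries, where $\mathrm{Fib}_j$ is the $j$th Fibonacci number. Day, Doubrov, and Zelenko \cite{DDZ} then showed that for $n=8$ a distribution of nonmaximal class does better, with 29 symmetries against 23. They conjectured that for $n>8$ the maximum among rank 3 distributions with $6$-dimensional square is attained in maximal class.

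Less is known in higher rank. For maximal class, an algebra bounding the symmetries is described in \cite{DZJacobi} in terms of the Jacobi symbol. Recently, Doubrov and Zelenko \cite{DZpseudo} answered a question of Agrachev \cite[Problem V]{Agrachev} by proving that analytic distributions which are controllable by regular abnormal extremals have finite-dimensional symmetry algebras. Their bound is the dimension of a generalized Tanaka prolongation. We know of no published estimate of it in terms of $n$.

Throughout, an $(r,n)$ distribution is a smooth bracket-generating distribution $D$ of rank $r$ on a connected $n$-dimensional manifold $M$, and $\sym(D)$ is its algebra of infinitesimal symmetries. Germs are treated by shrinking $M$. We attach the following constants to the parity of $r$:
\[
\begin{array}{llll}
r\text{ odd:}\quad & e=1,\quad & p=2,\quad & \theta=\tfrac12(1+\sqrt5)\approx1.618,\\[2pt]
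r\text{ even:} & e=2, & p=3, & \theta=1+2\cos(2\pi/7)\approx2.247.
\end{array}
\]

In Section \ref{section: sympl}, we recall the symplectification procedure and define \emph{abnormal controllability}, an infinitesimal form of controllability by abnormal extremals. We also define the \emph{abnormal corank} $c\geq1$. Every rank 3 distribution with $6$-dimensional square is abnormally controllable, and for these distributions $c=1$ is the condition of maximal class.

In Section \ref{section: counting}, we prove Theorem \ref{Thm: counting}. We pass to a nilpotent model and reduce its polynomial functions modulo a prime. The solutions remain linearly independent over the field of $q$th powers, which has index at most $q^N$. This step was suggested by the theorem of Curtis \cite{Curtis} that a simple module with restricted highest weight stays simple over the Lie algebra.

In Section \ref{section: bound}, we refine the count and obtain the main theorem on distributions:

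\begin{theorem}\label{Thm: bound}
If $D$ is an abnormally controllable $(r,n)$ distribution of abnormal corank $c$, then
\[
\dim\sym(D)\le\binom{n-r}{e}\,\min\Big\{p^{\,n-1},\ \theta^{\,n-1}\big(p/\theta\big)^{c+r-1}\Big\}.
\]
\end{theorem}

In Section \ref{section: models}, we show that the constant $\theta$ cannot be lowered in any rank greater than 2.

\begin{theorem}\label{Thm: models}
For each $r\ge3$ and $n\ge2r+1$, there is an abnormally controllable $(r,n)$ distribution of abnormal corank $1$ with $\dim\sym(D)\ge\theta^{\,n-2r+3}$.
\end{theorem}

Thus, for fixed $r\ge3$ and abnormal corank at most $o(n)$, the largest symmetry algebra has dimension $\theta^{\,n+o(n)}$. In rank 3, Theorem \ref{Thm: bound} gives the conjectured bound of \cite{DDZ} up to a factor $O\big(n\,(2/\theta)^c\big)$. It does not settle that conjecture. When $c$ is proportional to $n$, it only places the growth constant in rank 3 between the golden ratio and $2$.

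In Section \ref{section: curves}, we interpret Theorem \ref{Thm: counting} in projective geometry.

\begin{theorem}\label{Thm: curves}
Let $Z$ be an irreducible complex projective variety of dimension $N$ with a line bundle $\mathcal L$. Suppose that $Z$ has covering families of rational curves of $\mathcal L$-degree at most $\delta\geq1$ whose tangent lines span a bracket-generating distribution near a general point. Then
\[
h^0(Z,\mathcal L^m)\le q^N\ \text{ for each prime power }q>m\delta,\qquad \operatorname{vol}(\mathcal L)\le\delta^NN!.
\]
In particular, if $Z$ is embedded and the curves are lines, then $Z$ has degree at most $N!$ and spans a projective space of dimension at most $2^N-1$. Complete flag varieties attain both bounds.
\end{theorem}

The method of \cite{Nadel,Campana,KMM} gives $N^N$ in place of $N!$. We therefore also improve the classical degree bound for Fano manifolds of Picard number one.

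Finally, in Appendix \ref{Appendix}, we make Tanaka's finiteness theorem for pseudo-product structures effective.

\section{Symplectification and Abnormal Controllability}\label{section: sympl}

The constructions of the first two subsections follow \cite{DZJacobi,DZpseudo,DDZ}, except that we allow a choice of the line distribution.

\subsection{Abnormal Flows}
For a vector field $\xi$ on $M$, let $h_\xi(\lambda)=\lambda(\xi)$ be the corresponding function on $T^*M$. Its Hamiltonian vector field satisfies $\vec h_\xi(h_\zeta)=h_{[\xi,\zeta]}$. Each covector $\lambda$ in the annihilator $D^\perp$ defines a $2$-form $\omega_\lambda(v,v')=\lambda([v,v'])$ on the fiber of $D$. For $v$ in that fiber, $\vec h_v(\lambda)$ does not depend on the extension of $v$ to a section of $D$, and it is tangent to $D^\perp$ exactly when $v\in\ker\omega_\lambda$. The curves in $\mathbb PD^\perp$ tangent to the images of such vectors are the \emph{abnormal extremals}. They lie in
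\[
\Char(D)=\{[\lambda]\in\mathbb PD^\perp:\ker\omega_\lambda\neq0\}.
\]
This set is all of $\mathbb PD^\perp$ when $r$ is odd, and it is the zero set of the Pfaffian when $r$ is even.

\begin{definition}
An \emph{abnormal flow} of $D$ consists of a connected submanifold $\Sigma\subseteq\mathbb PD^\perp$ of codimension $e-1$, for which $\pi:\Sigma\to M$ is a surjective submersion with real analytic fibers, and a line distribution $\cC$ on $\Sigma$ whose integral curves are abnormal extremals. Put $\cV=\ker T\pi$. We call $D$ \emph{abnormally controllable} if it has an abnormal flow such that
\begin{enumerate}
\item[(A1)] $\cC\oplus\cV$ is bracket-generating on $\Sigma$;
\item[(A2)] no nonzero $\xi\in\sym(D)$ is annihilated by all covectors of $\Sigma$.
\end{enumerate}
\end{definition}

The rank of $\cV$ is $d=n-r-e$. The second condition is automatic in the standard situations.

\begin{lemma}\label{Lemma: A2}
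Assume \emph{(A1)}. Then \emph{(A2)} holds in each of the following cases:
\begin{enumerate}
\item each fiber of $\Sigma$ spans the fiber of $D^\perp$, and $D$ has no nonzero Cauchy characteristic vector field;
\item $\Sigma$ is open in $\Char(D)$, and $\cC$ is the whole kernel of the conformal $2$-form on the hyperplane distribution induced on $\Sigma$ by the contact structure of $\mathbb PT^*M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\in\sym(D)$ be annihilated by $\Sigma$. In the first case $\xi$ is a section of $D$, hence a Cauchy characteristic, hence zero.

In the second case, the flow of $\vec h_\xi$ preserves $\Char(D)$, so $\vec h_\xi$ is tangent to the cone over $\Sigma$. Since $h_\xi$ vanishes on this cone, $\vec h_\xi$ is skew-orthogonal to it and is annihilated by the Liouville form. Thus $\vec h_\xi$ projects into $\cC$. Where $\xi\ne0$, it follows that $\cC\oplus\cV=\pi^*\langle\xi\rangle$. This distribution is integrable, which contradicts (A1).
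\end{proof}

\subsection{The Jacobi Flag and the Abnormal Corank}
Define
\[
\cJ^{(1)}=\cC\oplus\cV,\qquad \cJ^{(-i)}=\cJ^{(1-i)}+[\cC,\cJ^{(1-i)}]\quad\text{for }i\ge0.
\]
The \emph{abnormal corank} $c$ of the flow is the least codimension of $\bigcup_i\cJ^{(-i)}(\lambda)$ in $T_\lambda\Sigma$, for $\lambda\in\Sigma$. It is attained on an open set. The kernel of the Liouville form contains $\cJ^{(1)}$ and is preserved by $\cC$, so $c\ge1$. Since $\cC\subseteq\pi^*D$ and $[\cV,\pi^*D]\subseteq\pi^*D$, we also have
\begin{equation}\label{J0}
\cJ^{(0)}\subseteq\pi^*D.
\end{equation}

For example, let $D$ have rank 3 and $6$-dimensional square, and take $\Sigma=\mathbb P\big(D^\perp\setminus(D^2)^\perp\big)$ with its characteristic line distribution. Equality then holds in \eqref{J0} \cite[\S2.2]{DDZ}, which gives (A1), and Lemma \ref{Lemma: A2} gives (A2). Here $c=1$ means that $D$ is of maximal class somewhere. In the analytic case, $c$ is the corank of a generic regular abnormal extremal trajectory. The $(3,8)$ distribution of \cite{DDZ} has $c=2$.

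\subsection{The Equations Satisfied by a Symmetry}

\begin{prop}\label{Prop: equations}
Let $D$ be abnormally controllable. Every nonempty open subset of $\Sigma$ contains a nonempty open set $\Sigma'$ carrying a generator $X$ of $\cC$, a commuting frame $Y_1,\ldots,Y_d$ of $\cV$, and a linear map $\xi\mapsto f_\xi$ from $\sym(D)$ to $C^\infty(\Sigma')$ such that
\begin{enumerate}
\item if $f_\xi$ vanishes on a nonempty open set, then $\xi=0$;
\item $Xf_\xi=\phi f_\xi$;
\item each $Y_{a_0}\cdots Y_{a_e}f_\xi$ is a linear combination of the functions $Y_{b_1}\cdots Y_{b_e}f_\xi$.
\end{enumerate}
The function $\phi$ and the coefficients in \emph{(3)} are smooth and independent of $\xi$.
\end{prop}

\begin{proof}
Choose a local frame $\zeta_0,\ldots,\zeta_{n-r-1}$ of $TM/D$ with $h_{\zeta_0}\ne0$ on $\Sigma'$. Put $f_\xi=h_\xi/h_{\zeta_0}$ and $\lambda_i=h_{\zeta_i}/h_{\zeta_0}$. For a section $v$ of $D$, the function $\vec h_v(h_\xi)=h_{[v,\xi]}$ vanishes on $D^\perp$. This proves (2).

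We have $f_\xi=a_0+\sum a_i\lambda_i$, where the $a_i$ are functions on $M$. If $e=1$, take $Y_a=\partial/\partial\lambda_a$, so that $Y_aY_bf_\xi=0$. If $e=2$, we may assume that $\Sigma'$ is a graph $\lambda_{d+1}=\psi$, where $\psi$ depends on $\lambda_1,\ldots,\lambda_d$ and the base point. We again take $Y_a=\partial/\partial\lambda_a$, and then $Y_aY_bf_\xi=a_{d+1}Y_aY_b\psi$. If all $Y_aY_b\psi$ vanish identically, (3) is clear. Otherwise, shrink $\Sigma'$ so that some $Y_iY_j\psi$ has no zeros. Then
\[
Y_aY_bY_{b'}f_\xi=\frac{Y_aY_bY_{b'}\psi}{Y_iY_j\psi}\,Y_iY_jf_\xi.
\]

For (1), consider the interior of the zero set of $h_\xi$ in $\Sigma$. It is preserved by the local flows of sections of $\cC$, since $h_\xi$ is constant along abnormal extremals. It is preserved by the local flows of sections of $\cV$, since $h_\xi$ is analytic on the fibers. By (A1) and the Chow--Rashevskii theorem, it is empty or equal to $\Sigma$. In the latter case $\xi=0$ by (A2).
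\end{proof}

\section{Proof of the Counting Theorem}\label{section: counting}

\subsection{The Nilpotent Model}
Let $X_1,\ldots,X_k$ be bracket-generating vector fields on an $N$-dimensional manifold, and give each a positive integer weight. The weight of a word or of an iterated bracket in the $X_i$ is the sum of the weights of its letters. Let $F^j$ be spanned by the brackets of weight at most $j$. After passing to an open subset, we assume that every $F^j$ has constant rank.

At a point $y$, the complexified \emph{symbol} $\m=\bigoplus_{j>0}\m_j$, where $\m_j=F^j(y)/F^{j-1}(y)$, is a graded nilpotent Lie algebra generated by the classes $\hat X_i$. Let $G$ be the corresponding simply connected complex group. We let $\m$ act on the polynomial ring $\CC[G]$ by left-invariant vector fields. The next lemma is a standard form of nilpotent approximation; compare \cite{Bellaiche}.

\begin{lemma}\label{Lemma: model}
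Let $S$ be a finite-dimensional space of functions, no nonzero element of which vanishes on a nonempty open set. For a suitable point $y$, there is a subspace $W\subseteq\CC[G]$ with $\dim W=\dim S$ and the following property. If $P$ is a word in the $X_i$ and $(P-Q)S=0$, where $Q$ is a combination of words of smaller weight with functions as coefficients, then $\hat PW=0$.
\end{lemma}

\begin{proof}
Let $S_m(y)\subseteq S$ consist of the functions whose $m$-jet vanishes at $y$. Choose $y$ and $m$ minimizing its dimension. For $y'$ near $y$, the spaces $S_m(y')=S_{m+1}(y')$ then form a subbundle of the trivial bundle with fiber $S$. Differentiating the equations which define $S_m$ shows that the derivatives of a section of $S_{m+1}$ are sections of $S_m$. Hence this subbundle is constant. Its elements vanish near $y$, so $S_m(y)=0$.

Choose a frame adapted to the filtration. The ordered monomials in this frame form a basis for the differential operators. Consider the operators of weight at most $j$, modulo those of smaller weight and those whose coefficients vanish at $y$. By the Poincar\'e--Birkhoff--Witt theorem, this quotient is $U(\m)_j$, and a word $T$ of weight $j$ has class $\hat T$.

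For $0\ne f\in S$, let $j$ be the least weight of an operator $T$ with $Tf(y)\ne0$. Then $T\mapsto Tf(y)$ is a linear form on $U(\m)_j$. It is represented by a unique weighted homogeneous polynomial $\hat f\in\CC[G]$ of degree $j$, through $\hat T\hat f(1)=Tf(y)$. The span $W$ of these polynomials is the associated graded space of $S$, so it has the same dimension. Finally, if $TP$ is a word of weight $j$, then
\[
\hat T\hat P\hat f(1)=TPf(y)=TQf(y)=0,
\]
because $TQ$ has weight less than $j$. Hence $\hat P\hat f=0$.
\end{proof}

From now on we work on $G$ and omit the hats.

\subsection{Reduction Modulo a Prime}\label{subsection: reduction}
In this subsection $p$ is any prime. Extend the $p$-adic absolute value of $\mathbb Q$ to an absolute value $|\cdot|$ on $\CC$. Let $R=\{s:|s|\le1\}$, and let $\kappa$ be its residue field, which is algebraically closed of characteristic $p$. We use Gauss's lemma in the following form. For a polynomial in $m$ variables, the maximum of its absolute value on $R^m$ exists and equals the largest absolute value of a coefficient, and this quantity is multiplicative.

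Let $\Gamma\subseteq G$ be the subgroup generated by the elements $\exp(sX_i)$ with $s\in R$. For $f\in\CC[G]$, put
\[
\|f\|=\sup_{g\in\Gamma}|f(g)|.
\]
The coefficients of the polynomial
\begin{equation}\label{word}
(s_1,\ldots,s_m)\mapsto f\big(\exp(s_1X_{i_1})\cdots\exp(s_mX_{i_m})\big)
\end{equation}
are the numbers $X_{i_1}^{a_1}\cdots X_{i_m}^{a_m}f(1)/(a_1!\cdots a_m!)$. Therefore $\|f\|$ is the largest absolute value of these linear functionals of $f$. Because of the grading, only finitely many of them are nonzero on a given finite-dimensional subspace of $\CC[G]$. They separate polynomials, since the $X_i$ generate $\m$. Thus $\|\cdot\|$ is a norm and the supremum is attained. Define
\[
A=\{f:\|f\|\le1\}\big/\{f:\|f\|<1\}.
\]
This is a ring of $\kappa$-valued functions on $\Gamma$, and $\Gamma$ acts on it by right translations.

\begin{lemma}\label{Lemma: field}
\leavevmode
\begin{enumerate}
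\item $A$ is a domain, and its field of fractions $K$ satisfies $[K:K^q]\le q^N$ for each power $q$ of $p$.
\item Each finite-dimensional subspace of $\CC[G]$ has a basis of elements of norm $1$ whose classes in $A$ are linearly independent over $\kappa$.
\item The elements of $K$ fixed by $\Gamma$ are the constants $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given two polynomials, choose for each a sequence $(i_1,\ldots,i_m)$ for which a coefficient of \eqref{word} attains its norm. Both norms are attained on the concatenation of the two sequences. By Gauss's lemma the norm is multiplicative, so $A$ is a domain.

Any $N+1$ elements of $\CC[G]$ satisfy a nonzero polynomial relation. Scale it so that its largest coefficient has absolute value $1$, and reduce. This shows that $K$ has transcendence degree at most $N$ over $\kappa$. Since $\kappa$ is perfect, each finitely generated subfield $K'\supseteq\kappa$ has $[K':K'^q]\le q^N$. Hence any $q^N+1$ elements of $K$ are linearly dependent over $K^q$.

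(2) The functionals above embed the subspace isometrically in some $\CC^m$ with the maximum norm. Apply Gaussian elimination, always taking a pivot of largest absolute value and scaling it to $1$. The resulting basis has norm $1$ and is unitriangular in the pivot coordinates.

(3) If $a/b$ is fixed, then $a(g\gamma)b(g)=a(g)b(g\gamma)$ for all $g,\gamma\in\Gamma$. Choosing $g$ with $b(g)\ne0$ shows that $a$ is a constant multiple of $b$.
\end{proof}

Call a linear operator $T$ on $\CC[G]$ \emph{integral} if $\|Tf\|\le\|f\|$ for all $f$. Such an operator acts on $A$. Suppose that $T(s)f$ is polynomial in $s$ for each $f$, and that $T(s)$ is integral for all $s\in R$. Gauss's lemma, applied to $s\mapsto T(s)f(g)$, shows that the coefficients of $T(s)$ are integral. In particular, the operators $X_i^j/j!$ are integral, being the coefficients of right translation by $\exp(sX_i)$. They define ring homomorphisms
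\[
\tau_i:A\to A[s],\qquad \tau_i(a)=\sum_js^j\,\frac{X_i^j}{j!}\,a.
\]
Specializing $s$ in $\kappa$ gives the action of the generators of $\Gamma$.

\begin{prop}\label{Prop: independence}
Let $q$ be a power of $p$, and let $f_1,\ldots,f_h\in\CC[G]$ have norm $1$ and satisfy $X_i^qf_j=0$ for all $i$ and $j$. If their classes $\bar f_j\in A$ are linearly independent over $\kappa$, then they are linearly independent over $K^q$.
\end{prop}

\begin{proof}
Suppose not. After renumbering and clearing denominators, there is a relation
\begin{equation}\label{relation}
\sum_{j=1}^mb_j^q\bar f_j=0,\qquad 0\ne b_j\in A,
\end{equation}
with $m$ minimal. Apply $\tau_i$ to it. In characteristic $p$ we have $\tau_i(b_j)^q\equiv b_j^q$ modulo $s^q$, so
\[
\sum_jb_j^q\,\tau_i(\bar f_j)\equiv0\pmod{s^q}.
\]
The left side has degree less than $q$ in $s$, so it is zero. Consequently, $\sum b_j^q\,\gamma\bar f_j=0$ for each generator $\gamma$ of $\Gamma$. Applying $\gamma^{-1}$ gives
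\[
\sum_j(\gamma^{-1}b_j)^q\bar f_j=0.
\]
By minimality, this relation is proportional to \eqref{relation}. Hence each $b_j/b_1$ is fixed by $\Gamma$, and it lies in $\kappa$ by Lemma \ref{Lemma: field}. Dividing \eqref{relation} by $b_1^q$ now gives a relation over $\kappa$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: counting}}
A solution which vanishes on a nonempty open set vanishes identically. In the holomorphic case this is clear. In the smooth case, uniqueness for linear ordinary differential equations shows that the interior of its zero set is preserved by the local flows of the $X_i$, and we apply the Chow--Rashevskii theorem.

Let $S$ be a finite-dimensional space of solutions, and give each $X_i$ weight $1$. Lemma \ref{Lemma: model} yields $W\subseteq\CC[G]$ with $\dim W=\dim S$ and $X_i^qW=0$. Lemma \ref{Lemma: field} and Proposition \ref{Prop: independence} then give
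\[
\dim S\le[K:K^q]\le q^N.
\]

For the case of equality, let $v$ be a highest weight vector of the irreducible module $V$ with highest weight $(q-1)\rho$, where $\rho$ is the sum of the fundamental weights. Let the $X_i$ be the negative simple root vectors, and let $G$ be the group they generate. Then $X_i^qv=0$ and $Gv$ spans $V$. The functions $g\mapsto\langle\alpha,gv\rangle$ with $\alpha\in V^*$ therefore form a space of solutions of dimension $\dim V$. By Weyl's formula, $\dim V=q^{\dim G}$. \qed

\section{The Symmetry Bound in Arbitrary Rank}\label{section: bound}

We return to the constants $e$, $p=e+1$, and $\theta$ of the Introduction. Let $T(k)$ be the number of sequences $(m_1,\ldots,m_k)$ in $\{0,\ldots,e\}$ with $m_i+m_{i+1}\le e$ for all $i$, and put $T(0)=1$. Let $B$ be the symmetric $p\times p$ matrix with $B_{ij}=1$ if $i+j\le e$ and $B_{ij}=0$ otherwise, where $0\le i,j\le e$. Its characteristic polynomial is $t^2-t-1$ or $t^3-2t^2-t+1$, so its largest eigenvalue is $\theta$. For $k\ge1$, the number $T(k)$ is the sum of the entries of $B^{k-1}$. Also $T(k+l)\le T(k)T(l)$. It follows that
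\begin{equation}\label{T bounds}
\theta^k\le T(k)\le p\,\theta^{k-1}\le p^k\qquad\text{for }k\ge1.
\end{equation}

\subsection{The Weighted Symbol}
Let $D$ be as in Theorem \ref{Thm: bound}, and put $N=\dim\Sigma=n+d$. Apply Proposition \ref{Prop: equations} inside the open set where the abnormal corank is attained. Give $X$ weight $1$ and each $Y_a$ weight $L=N+2$. Then $F^j=\cC$ for $1\le j<L$, and $F^{L+i}=\cJ^{(1-i)}$ for $0\le i<L$.

Fix a finite-dimensional subspace of $\sym(D)$. Lemma \ref{Lemma: model} gives a symbol $\m$ and a subspace $W\subseteq\CC[G]$ of the same dimension with
\begin{equation}\label{model equations}
XW=0,\qquad Y_{a_0}\cdots Y_{a_e}W=0\quad\text{for all }a_0,\ldots,a_e.
\end{equation}

The Jacobi flag has constant rank on our open set, so it stabilizes in fewer than $N$ steps. Thus
\[
\m=\langle X\rangle\oplus\mathfrak e\oplus\m',\qquad \mathfrak e=\bigoplus_{L\le j<2L}\m_j,\qquad \m'=\bigoplus_{j\ge2L}\m_j,
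\]
where $\dim\m'=c$ and $[\mathfrak e,\mathfrak e]\subseteq\m'$. The space $\mathfrak e$ is generated from $\m_L$ by $\ad X$. Replace the $Y_a$ by a basis of $\m_L$ adapted to the kernels of the powers of $\ad X$; this preserves \eqref{model equations}. Then $\mathfrak e$ has a basis
\[
Y_{a,i}=\frac{1}{i!}(\ad X)^iY_a,\qquad 1\le a\le d,\quad 0\le i\le k_a,
\]
and $(\ad X)^{k_a+1}Y_a=0$. By counting dimensions and by \eqref{J0},
\begin{equation}\label{rows}
\sum_ak_a=n-1-c,\qquad \#\{a:k_a>0\}\le r-1.
\end{equation}

\subsection{The Relations in Characteristic $p$}
Apply Subsection \ref{subsection: reduction} to the generators $X,Y_1,\ldots,Y_d$ and the prime $p$. Choose a basis of $W$ as in Lemma \ref{Lemma: field}, and let $U\subseteq K$ be the span of its classes over $K^p$. By \eqref{model equations} and Proposition \ref{Prop: independence},
\[
\dim_{K^p}U=\dim W.
\]
The fields $Y_{a,i}$ are the coefficients of $Y_a(t)=\Ad(\exp tX)Y_a$. They are therefore integral, and they induce derivations of $K$.

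\begin{lemma}\label{Lemma: derivations}
The derivations $X$ and $Y_{a,i}$ of $K$ are linearly independent over $K$.
\end{lemma}

\begin{proof}
Write the elements of $G/\exp\m'$ as $\exp\big(\sum y_{a,i}Y_{a,i}\big)\exp(xX)$, and regard $x$ and $y_{a,i}$ as polynomials on $G$. Since
\[
\Ad(\exp xX)Y_{a,i}=\sum_j\binom{i+j}{i}x^jY_{a,i+j},
\]
the elements with all coordinates in $R$ form a subgroup. It contains the image of $\Gamma$, so the coordinates have norm at most $1$. The matrix of their derivatives along $X$ and the $Y_{a,i}$ is the identity at $1\in\Gamma$. Its determinant is thus a nonzero element of $A$.
\end{proof}

Let $\mathcal D$ be the algebra of $K^p$-linear endomorphisms of $K$. We have $[K:K^p]=p^{N'}$ with $N'\le N$. By the theory of $p$-bases \cite[Chapter IV]{Jacobson}, $\Der K$ has dimension $N'$ over $K$, and $\mathcal D$ is generated by $K$ and $\Der K$. Complete the derivations of Lemma \ref{Lemma: derivations} to a basis of $\Der K$ by adding at most $c$ further derivations.

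Filter $\mathcal D$ by the number of factors from $\Der K$. Commutators and $p$th powers of derivations are derivations. Hence $\operatorname{gr}\mathcal D$ is commutative, and it is spanned over $K$ by the monomials in our basis with all exponents less than $p$. Let $I\subseteq\mathcal D$ be the left ideal of operators vanishing on $U$. Restriction identifies $\mathcal D/I$ with $\operatorname{Hom}_{K^p}(U,K)$, so
\begin{equation}\label{dim W}
\dim W=\dim_K\big(\operatorname{gr}\mathcal D/\operatorname{gr}I\big).
\end{equation}

\begin{lemma}\label{Lemma: symbols}
For each $a$, the ideal $\operatorname{gr}I$ contains the coefficients of $Y_a'(t)\,Y_a(t)^{p-1}$, where the prime denotes the derivative in $t$.
\end{lemma}

\begin{proof}
Write $Y=Y_a$ and $Z_j=(\ad Y)^jX/j!$. The fields $Z_j$ are the coefficients of $\Ad(\exp sY)X$, so they are integral. In characteristic zero, both $X$ and $Y^p$ annihilate $W$, and hence so does
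\[
P=\frac{1}{p!}[Y^p,X]=\sum_{j=1}^pZ_j\,\frac{Y^{p-j}}{(p-j)!}.
\]
Right translation by $\exp(tX)$ fixes $W$ pointwise, so $P(t)=\Ad(\exp tX)P$ also annihilates $W$.

The numbers $(p-j)!$ are units in $R$, and the coefficients of $\Ad(\exp tX)Z_j$ are integral vector fields. Each coefficient of $P(t)$ is therefore an $R$-linear combination of products of at most $p$ integral vector fields, and it reduces to an element of $I$. Only the term $j=1$ has $p$ factors. Since $Z_1=-[X,Y]$, this term is $-Y'(t)Y(t)^{p-1}/(p-1)!$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: bound}}
We bound \eqref{dim W} by a spanning set of monomials. The difference conditions which appear are those of Feigin and Stoyanovsky \cite{FS}.

Let $0\le i<k_a$ and $0<b<p$, and put $m=pi+b$. In commuting variables, the coefficient of $t^{m-1}$ in $Y_a'(t)Y_a(t)^{p-1}$ contains the monomial
\begin{equation}\label{balanced}
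Y_{a,i}^{\,p-b}\,Y_{a,i+1}^{\,b}
\end{equation}
with coefficient $\frac mp\binom pb$. This integer is prime to $p$. Every other monomial in the same coefficient has degree $p$ and index sum $m$, so the sum of the squares of its indices is strictly larger. By Lemma \ref{Lemma: symbols}, any monomial divisible by \eqref{balanced} can thus be replaced, modulo $\operatorname{gr}I$, by monomials with a larger sum of squares. This process terminates.

By \eqref{model equations}, the ideal $\operatorname{gr}I$ also contains $X$ and all products of $e+1$ of the $Y_{a,0}$. The quotient is therefore spanned by the monomials with exponents at most $e$ such that
\begin{itemize}
\item $X$ does not occur;
\item the total degree in $Y_{1,0},\ldots,Y_{d,0}$ is at most $e$;
\item the exponents of $Y_{a,i}$ and $Y_{a,i+1}$ add up to at most $e$.
\end{itemize}
Since $d+e=n-r$, we obtain
\[
\dim W\le\binom{n-r}{e}\,p^c\prod_aT(k_a).
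\]
By \eqref{T bounds} and \eqref{rows}, the product is at most $p^{n-1-c}$ and at most $(p/\theta)^{r-1}\theta^{n-1-c}$. The subspace of $\sym(D)$ was arbitrary, so the theorem follows. \qed

\section{Distributions of Abnormal Corank 1 with Large Symmetry}\label{section: models}

\subsection{The Models}
Write $r=2+e+2s$ with $s\ge0$, and put $k=n-2r+2\ge3$. Let $\mathfrak n$ be the $n$-dimensional Lie algebra with basis
\[
x;\quad y_1,\ldots,y_k;\quad u_0,\ldots,u_{e-1};\quad w_0,\ldots,w_e;\quad a_j,a_j',b_j,b_j'\quad(1\le j\le s)
\]
and nonzero brackets
\begin{gather*}
[x,y_i]=y_{i+1}\quad(i<k),\qquad [y_1,u_i]=w_i,\qquad [x,u_i]=w_{i+1},\\
[x,a_j]=a_j',\qquad [x,b_j]=b_j',\qquad [a_j,b_j]=w_0.
\end{gather*}
The Jacobi identity holds because the only nonzero double brackets of basis elements are $\pm[x,[x,y_i]]$. Let $D$ be the left-invariant distribution spanned by $x,y_1,u_i,a_j,b_j$ on the simply connected group $M$ with Lie algebra $\mathfrak n$.

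For $r=3$ this is the model of \cite{DZlarge}. For $r=4$ it extends the flat $(4,7)$ distribution of type $C_3/P_2$ discussed in \cite[Appendix A]{DDZ}. A separate study of rank 4 distributions of this kind is announced there and in \cite{DZpseudo}.

\begin{prop}\label{Prop: model corank}
The distribution $D$ is abnormally controllable with abnormal corank $1$.
\end{prop}

\begin{proof}
Trivialize $T^*M$ by left translations. Let $\Sigma$ consist of the covectors $\lambda\in D^\perp$ such that, for some $\tau\in\RR$, we have $\lambda(w_i)=\tau^i$ for $0\le i\le e$. It is a connected submanifold of codimension $e-1$ in $\mathbb PD^\perp$, and its fibers span. Put
\[
v(\lambda)=x-\tau y_1+\lambda(y_2)u_0+\lambda(y_3)(u_1-\tau u_0)+\sum_j\big(\lambda(a_j')b_j-\lambda(b_j')a_j\big),
\]
omitting the term with $\lambda(y_3)$ when $e=1$. The bracket relations show that $\omega_\lambda(v,\cdot)$ vanishes on $y_1,u_i,a_j,b_j$. It also vanishes on $v$, so $v\in\ker\omega_\lambda$. The $w_i$ are central, so $X=\vec h_v$ is tangent to $\Sigma$. It defines an abnormal flow.

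The vector $v$ and its derivatives along the fiber span $D$. Thus $\cJ^{(0)}=\pi^*D$, which gives (A1). No nonzero element of $D$ commutes with both $x$ and $y_1$, so Lemma \ref{Lemma: A2} gives (A2).

The horizontal part of $X$ is $v(\lambda)$, and its vertical part is $\dot\lambda=\lambda([v,\cdot])$. Let $\lambda^0$ be the element of the dual basis corresponding to $w_0$. At $\lambda^0$ we have $v=x$, and the vertical part vanishes. Hence $(\ad X)^jz=(\ad x)^jz$ at $\lambda^0$ for each $z\in\mathfrak n$. The spaces $(\ad x)^jD$ together contain every basis element except $w_0$, so $c=1$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: models}}
Let $\nu(t)=(1,t,\ldots,t^k)\in\RR^{k+1}$, and let $z_0,\ldots,z_k$ be the coordinates on $\RR^{k+1}$. Denote by $\mathcal P$ the space of polynomials $\Phi(z)$ with
\[
\partial_{\nu(t)}^{\,e+1}\Phi=0\quad\text{for all }t.
\]
We embed $\mathcal P$ in $\sym(D)$ and then estimate its dimension.

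The quotient of $\mathfrak n$ by the ideal spanned by the $u_i,w_i,a_j,a_j',b_j,b_j'$ has basis $x,y_1,\ldots,y_k$. Its group can be identified with $\RR\times\{z_0=0\}$ so that $x=\partial_t$ and $y_i=\partial_{\nu^{(i)}(t)}$. For $\Phi\in\mathcal P$, define functions on this group, and hence on $M$, by
\[
\beta_i=\frac1{i!}\,\partial_{\nu(t)}^{\,i}\Phi\,\Big|_{z_0=0},\qquad 0\le i\le e.
\]
Differentiation in $t$ gives
\[
x\beta_0=0,\qquad x\beta_i=y_1\beta_{i-1}\quad(1\le i\le e),\qquad y_1\beta_e=0.
\]
These are exactly the conditions for the vector field
\[
\xi_\Phi=\sum_{i=0}^e\beta_iw_i-\sum_{i=0}^{e-1}(y_1\beta_i)u_i
\]
to satisfy $[x,\xi_\Phi]\in D$ and $[y_1,\xi_\Phi]\in D$. This field commutes with $u_i,a_j,b_j$, so it is a symmetry. The map $\Phi\mapsto\xi_\Phi$ is injective because $\Phi\big(z+\sigma\nu(0)\big)=\sum_i\beta_i(0,z)\sigma^i$ when $z_0=0$.

As in \cite{DZlarge}, we obtain elements of $\mathcal P$ from Hankel minors. Let $0\le\mu_1<\cdots<\mu_l\le k$ satisfy $\mu_{i+1}-\mu_i\ge2$, and put
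\[
\Delta_\mu=\det\big(z_{\mu_i-i+j}\big)_{1\le i,j\le l}.
\]
Moving $z$ in the direction $\nu(t)$ changes the matrix by a matrix of rank $1$, so $\Delta_\mu$ is affine in that direction. A product of at most $e$ such minors therefore belongs to $\mathcal P$. Give $z_i$ the weight $i^2$. Since $\mu_i-i$ is strictly increasing, the rearrangement inequality shows that $z_{\mu_1}\cdots z_{\mu_l}$ is the unique term of largest weight in $\Delta_\mu$.

Now take a monomial in which the exponents of any two consecutive variables add up to at most $e$. Write it as $z_{\mu_1}\cdots z_{\mu_l}$ with $\mu_1\le\cdots\le\mu_l$, so that $\mu_{i+e}-\mu_i\ge2$. Group the factors according to the residue of $i$ modulo $e$. The product of the corresponding minors lies in $\mathcal P$ and has the given monomial as its unique term of largest weight. These products are linearly independent, so
\[
\dim\sym(D)\ge\dim\mathcal P\ge T(k+1)\ge\theta^{k+1}=\theta^{\,n-2r+3}.
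\]
Together with Proposition \ref{Prop: model corank}, this proves the theorem. \qed

\section{Interpretation via Rational Curves}\label{section: curves}

When $e=1$, the polynomials in $\mathcal P$ map $\CC^{k+1}$ to a projective variety covered by lines, and they are its hyperplane sections. Theorem \ref{Thm: curves} bounds the number of hyperplane sections of all varieties of this kind.

\begin{proof}[Proof of Theorem \ref{Thm: curves}]
Let $z\in Z$ be a general point. Choose finitely many general members of the families through $z$ whose tangent lines span the distribution at $z$. The evaluation maps of the families are submersions at the chosen points. Each chosen curve therefore belongs to a local subfamily $\mathbb P^1\times B_i\to Z$, with $\dim B_i=N-1$, which is a local biholomorphism at the chosen point. Let $t$ be an affine coordinate on $\mathbb P^1$ near that point, and let $X_i$ be the image of $\partial/\partial t$. These holomorphic vector fields span the distribution near $z$, so they are bracket-generating there.

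After shrinking $B_i$, the pullback of $\mathcal L$ is $\mathcal O(\delta_i)$ with $\delta_i\le\delta$. Fix a trivialization of $\mathcal L$ near $z$. A section of $\mathcal L^m$ becomes a function $f$ such that $g_i^{-m}f$ is a polynomial of degree at most $m\delta$ in $t$, where $g_i$ is a fixed function without zeros. Thus
\[
X_i^{m\delta+1}\big(g_i^{-m}f\big)=0,
\]
and Theorem \ref{Thm: counting} gives $h^0(Z,\mathcal L^m)\le q^N$. The least prime greater than $m\delta$ is $(1+o(1))m\delta$, which gives the bound on the volume.

For lines, take $\delta=m=1$ and $q=2$. On a complete flag variety embedded by the weight $\rho$, the lines attached to the simple roots span a bracket-generating distribution. Weyl's formula gives $h^0(\mathcal L^m)=(m+1)^N$, so both bounds are attained.
\end{proof}

\begin{corollary}
Let $Z$ be a Fano manifold of dimension $N$ and Picard number one, and let $\delta$ be the least anticanonical degree of a free rational curve on $Z$. Then
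\[
(-K_Z)^N\le\delta^NN!\le(N+1)^NN!.
\]
If $\delta=2$, then $(-K_Z)^N\le(N+1)^N$, which is the degree of projective space.
\end{corollary}

\begin{proof}
By Mori's theorem, such curves exist and $\delta\le N+1$; see \cite{Kollar}. It is well known that the tangent lines of their deformations span a bracket-generating distribution. We recall why.

Otherwise they generate a saturated foliation $\mathcal F\subsetneq T_Z$. A general curve of the family is tangent to $\mathcal F$ and avoids its singular set, which has codimension at least $2$ \cite[II.3.7]{Kollar}. The Bott connection shows that $T_Z/\mathcal F$ has degree zero on this curve. Since $\operatorname{Pic}Z\cong\mathbb Z$, the determinant of $T_Z/\mathcal F$ is trivial. This produces a nonzero holomorphic form of positive degree, and a Fano manifold has none.

Theorem \ref{Thm: curves} now applies to $-K_Z$. The last statement follows from $2^NN!\le(N+1)^N$.
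\end{proof}

\appendix
\section{Pseudo-product symbols}\label{Appendix}

Let $\m=\m_1\oplus\cdots\oplus\m_\mu$ be a real graded Lie algebra of dimension $N$ generated by $\m_1$. Suppose that $\m_1=\mathfrak e\oplus\mathfrak f$ with $\mathfrak e$ and $\mathfrak f$ abelian, and that $\m_1$ contains no nonzero central element. Let $\mathfrak g$ be the algebra of vector fields on the simply connected group $G$ of $\m$ which preserve the left-invariant distributions $\mathfrak e$ and $\mathfrak f$. Tanaka \cite{Tanaka} proved that $\mathfrak g$ is finite-dimensional and that its dimension bounds the symmetries of every pseudo-product structure with this symbol.

\begin{prop}
For each prime power $q\ge\mu$, we have $\dim\mathfrak g\le(N-\dim\m_1)\,q^N$.
\end{prop}

\begin{proof}
Write $\xi\in\mathfrak g$ as a function $G\to\m$. For $X\in\mathfrak e$, the function $X\xi+[X,\xi]$ takes values in $\mathfrak e$. Since $[X,\mathfrak e]=0$, the class $\bar\xi$ of $\xi$ modulo $\mathfrak e$ satisfies $X\bar\xi=-(\ad X)\bar\xi$, and hence $X^\mu\bar\xi=0$. The same holds for $\mathfrak f$. Each of the $N-\dim\m_1$ components of $\xi$ modulo $\m_1$ therefore lies in a space of dimension at most $q^N$, by Theorem \ref{Thm: counting}. If all these components vanish, then $\xi$ is a Cauchy characteristic of $\m_1$, so $\xi=0$.
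\end{proof}

\end{document}
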